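\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{cor}[thm]{COROLLARY}

\newcommand{\secref}[1]{\S\ref{#1}}
\newcommand{\tref}[1]{Theorem~\ref{#1}}
\newcommand{\cref}[1]{Corollary~\ref{#1}}
\newcommand{\lref}[1]{Lemma~\ref{#1}}

\def\Z{{\mathbb Z}} \def\R{{\mathbb R}} \def\C{{\mathbb C}}
\def\scrb{{\mathcal B}} \def\scrd{{\mathcal D}} \def\scre{{\mathcal E}}
\def\scrg{{\mathcal G}} \def\scrp{{\mathcal P}} \def\scrq{{\mathcal Q}}
\def\scrt{{\mathcal T}} \def\scrx{{\mathcal X}} \def\scrz{{\mathcal Z}}
\def\La{{\mathfrak a}} \def\Lc{{\mathfrak c}} \def\Lg{{\mathfrak g}}
\def\Lk{{\mathfrak k}} \def\Ll{{\mathfrak l}} \def\Ln{{\mathfrak n}}
\def\Lp{{\mathfrak p}} \def\Ls{{\mathfrak s}}
\def\eps{\varepsilon} \def\tm{\widetilde m}
\def\Id{{\rm Id}} \def\Dom{{\rm Dom}}

\begin{document}

\title[Freeness and invariant geometry]
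{Freeness and invariant geometry in frame bundles of real analytic actions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove P.~Olver's freeness conjecture, in frame bundles, for real analytic
volume preserving actions of higher rank lattices on closed manifolds.
Without any ergodicity assumption, such an action preserves a connection on a
dense open set, and that set is a union of products of affine actions with
trivial ones. We also show that a real analytic action of any Kazhdan group on
a closed connected manifold is isometric as soon as it preserves one
probability measure on the frame bundle.
\end{abstract}

\maketitle

\section{Introduction\label{sect-intro}}

To build a moving frame for a group action, one needs an open set of jets on
which the prolonged action is free and proper. P.~Olver conjectured that
every effective action does become free on some nonempty open set of jets.
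S.~Adams disproved this for the group $\Z$, first for $C^\infty$ actions
\cite{A1} and then for real analytic ones \cite{A2}. In his examples, finite
orbits are dense in every frame bundle. For a connected Lie group, the
frame bundle conjecture holds exactly when the center is compact
\cite{A1,A3}. For arbitrary groups one has freeness on a comeager set
\cite{AO,A4}, but such a set need not have interior.

This paper concerns discrete groups with property (T), acting real
analytically on a closed connected manifold $M$ of any dimension.

Suppose first that $\Gamma$ is a lattice in a simple group of higher rank, such
as ${\rm SL}_3(\Z)$, and that $\Gamma$ preserves a volume. In
\tref{thm-lattice} we find a dense open invariant set $U\subseteq M$ with an
invariant $C^\infty$ connection. If the action is effective, it is therefore
free on the first order frame bundle of $U$. It is also proper there, unless it
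is isometric on all of $M$. Moreover, $U$ is a disjoint union of open invariant
pieces, each the product of a ball, on which $\Gamma$ acts trivially, with an
open conull part of an affine action.

Next let $\Gamma$ be any Kazhdan group, and assume no volume. In
\tref{thm-kazhdan} we show that, if $\Gamma$ preserves a probability measure on
the first order frame bundle, then it preserves a real analytic Riemannian
metric on $M$. Thus a measurable invariant metric, defined almost everywhere for a
single invariant measure, however singular, forces the whole action to be
isometric. One consequence (\cref{cor-surface}) is that a real analytic action of
a Kazhdan group on a closed surface has finite image if it preserves any
probability measure.

Both theorems settle the real analytic case of old problems in Zimmer's program;
see \cite{F}. The first is whether volume preserving lattice actions are
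geometric and algebraic on a dense open set. It goes back to Katok and Lewis
\cite{KL}, whose examples show that one cannot take $U=M$ \cite{BF}. The closest
earlier work is that of Rodriguez Hertz and Wang \cite{RW2}, who recently
obtained the homogeneous classification, on an open set of full volume, when
the volume is {\it ergodic}. What is new in \tref{thm-lattice} is the general
case. There the ergodic components can be null sets, and superrigidity
provides only measurable dependence on the component.

The second problem is whether, for Kazhdan groups, a measurable invariant metric
yields a smooth one. For volume preserving actions, Zimmer \cite{Z3} proved that
it yields discrete spectrum. Brown, Fisher and Hurtado \cite{BFH} obtain an
invariant metric from strong property (T), given subexponential growth of
derivatives uniformly on $M$. \tref{thm-kazhdan} uses only property (T) and one
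measure.

Our starting point, \tref{thm-lin}, linearizes cocycles of analytic germs. For
ergodic actions of higher rank lattices this is due to Rodriguez Hertz and Wang
\cite{RW1}, who also use a spectral gap; the case of a fixed point is in
\cite{CG}. We give a full proof, because we need Kazhdan groups and nonergodic
measures. The pruning in \secref{sect-cohom} is adapted from the theory of
expander graphs. The use of recurrence along a singular direction to produce
symmetries, in \secref{sect-generic} and \secref{sect-symm}, comes from Katok
and Spatzier \cite{KS}.

We make no claim about $C^\infty$ actions, or about freeness for
nonisometric lattice actions without an invariant volume.

\section{Miscellaneous notation and terminology\label{sect-notation}}

Throughout, ``analytic'' means real analytic, and $M$ is a closed connected
analytic $n$-manifold, analytically embedded in a Euclidean space. A
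{\bf volume} is a finite measure with a positive $C^\infty$ density. Let
$V:=\R^n$. The open balls of radius $r$ about $0$ in $V$ and in $\C^n$ are $B_r$
and $B_r^\C$. For a subspace $V'\subseteq V$, let $V'_r:=V'\cap B_r$. We write
$F_kM$ for the frame bundle of order $k$. A point of $F_1M$ is a linear
isomorphism $u:V\to T_xM$.

A {\bf chart} is the germ at $0$ of an analytic local diffeomorphism
$h:V\to M$, and $h(0)$ is its {\bf center}. Let $\scre$ be the set of charts,
with the topology of convergence of Taylor coefficients. Let $\scre_N$ be the
set of $h\in\scre$ that extend holomorphically to $B^\C_{1/N}$, are bounded
there by $N$, and satisfy $|Dh(0)v|\ge|v|/N$ for all $v$. The sets $\scre_N$ are
compact and exhaust $\scre$. A set of charts is {\bf uniform} if it lies in some
$\scre_N$. Let $\Dom(h)$ be the largest open subset of $V$, star-shaped about
$0$, to which $h$ extends as an analytic local diffeomorphism. The extension is
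also called $h$. For an analytic diffeomorphism $\gamma$ of $M$ and
$a\in{\rm GL}(V)$, we have $\Dom(\gamma ha)=a^{-1}\Dom(h)$. Let $\scrd$ be the
group of germs of analytic diffeomorphisms of $V$ fixing $0$.

A {\bf Kazhdan group} is a countable discrete group with property (T). A
{\bf higher rank group} is the group $G$ of real points of a connected, simply
connected, almost $\R$-simple algebraic group of real rank at least $2$. A
{\bf higher rank lattice} is a lattice in such a $G$; it is a Kazhdan group. We
fix a Cartan decomposition $\Lg=\Lk\oplus\Lp$. Modules are finite dimensional. An
inner product on a $G$-module is {\bf adapted} if $\Lk$ acts by skew-adjoint and
$\Lp$ by self-adjoint operators. Every module has one. Given a representation
$\pi$ of $G$ on $V$, with adapted inner product, $V^0$ is the space of fixed
vectors and $V^1:=(V^0)^\perp$. For $Z\in\Lg$ we write $Zv:=d\pi(Z)v$ and
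$e^Z:=\pi(\exp Z)$. Since $\Lp$ generates $\Lg$, the space $V^1$ is spanned by
eigenvectors of elements of $\Lp$ with positive eigenvalues.

We use the following published results. Cocycles are Borel, over measure
preserving actions on standard probability spaces.
\begin{itemize}
\item[(Q1)] A Kazhdan group or a higher rank group carries a symmetric,
compactly supported probability measure $\nu_0$ that acts with norm at most
$0.01$ in every unitary representation without nonzero fixed vectors \cite{BHV}.
\item[(Q2)] In an ergodic probability preserving action of a higher rank group,
$\exp Z$ is ergodic for every $Z\in\Lp\backslash\{0\}$ (Moore; see
\cite[Ch.~2]{Z1}).
\item[(Q3)] Over an ergodic action of a Kazhdan group, a cocycle into an
amenable Lie group \cite[9.1.1]{Z1}, or into ${\rm GL}_2(\R)$ \cite{Z2,J}, is
cohomologous to a cocycle into a compact subgroup.
\item[(Q4)] Let $\Gamma\subseteq G$ be a higher rank lattice, and let $\alpha$ be
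a cocycle of $\Gamma$ into a real algebraic group, with each
$\alpha(\gamma,\cdot)$ bounded. Up to a null set, the space is a countable
disjoint union of invariant sets, on each of which $\alpha$ is cohomologous to
$\pi(\gamma)c(\gamma,x)$. Here $\pi$ is a continuous homomorphism defined on $G$,
and $c$ takes values in a compact group centralizing $\pi(G)$ \cite{FM,FMW}.
\end{itemize}

In \lref{lem-nu}, \secref{sect-cohom} and \secref{sect-iteration} we treat two
cases together:
\begin{itemize}
\item[(K)] $G$ is a Kazhdan group and $\pi$ is its trivial representation on $V$;
\item[(L)] $G$ is a higher rank group and $\pi$ is a representation on $V$ for
which the standard inner product is adapted.
\end{itemize}

\section{Miscellaneous results\label{sect-misc}}

\begin{lem}\label{lem-nu}
There is a symmetric, compactly supported probability measure $\nu$ on $G$ with
the property in {\rm(Q1)} and, in case {\rm(L)}, with this one as well: for
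every nontrivial irreducible complex $G$-module $W$, with adapted norm, and every
$w\in W$,
$$\nu\{g\,:\,|gw|\ge2|w|\}\ \ge\ 0.9.$$
\end{lem}

\begin{proof}
In case (K), take $\nu_0$. In case (L), fix an $\mathfrak{sl}_2$-triple in $\Lg$
with semisimple element $H_0\in\Lp$ and nilpositive element $E_0$. Let $\ell$ be
the largest eigenvalue of $H_0$ on $W$. It is a positive integer, $-\ell$ is the
smallest eigenvalue, and $E_0^{\ell+1}=0$ on $W$. Below, $c$ denotes various
constants independent of $W$.

The norm of $W$ is invariant under the compact form $G_u\subseteq G_\C$, and the
$G_u$-conjugates of $H_0$ span $\Lg_\C$. So unit vectors of $\Lg_\C$ act with
norm at most $c\ell$. Hence a fixed compact subset of $G$ acts with norms at most
$c^\ell$, and Weyl's formula gives $\dim W\le c^\ell$.

Let $E_1,\ldots,E_d$ be a basis of $\Lg$ made of conjugates of $E_0$, repeated so
many times that $\Psi(t):=\exp(t_1E_1)\cdots\exp(t_dE_d)$ maps the closed unit
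polydisk $\Delta$ onto a set containing $G_u$. For unit vectors $v,w\in W$, the
polynomial $P(t):=\langle\Psi(t)w,v\rangle$ has degree at most $\ell$ in each
variable. By Schur orthogonality, $\max_\Delta|P|\ge(\dim W)^{-1/2}$. We have
$\int_0^1\log|s-a|\,ds\ge\log(1+|a|)-c$ for all $a\in\C$. Factoring $P$ in one
variable at a time, we get
$$\int_{[0,1]^d}\log|P|\ \ge\ \log\max_\Delta|P|-c\ell.$$
By Markov's inequality, $|P|\ge c^{-\ell}$ on a subset of $[0,1]^d$ of measure at
least $0.9$.

Let $\nu$ be the law of $g=b_1^{-1}\Psi(t')^{-1}\exp(\pm TH_0)\Psi(t)b_2$, where
$b_1,b_2$ have law $\nu_0$, where $t,t'\in[0,1]^d$ and the sign are uniform, and
all are independent. Then $\nu$ is symmetric and has the property in (Q1). Fix
$b_2$ and the sign, and let $v$ be a unit eigenvector of $H_0$ for $\pm\ell$. With
probability at least $0.9$ we get $|gw|\ge e^{T\ell}c^{-\ell}|w|$. Take
$e^T\ge2c$.
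\end{proof}

\begin{lem}\label{lem-overlap}
Given $N$, there are $0<2\delta<\rho<1/N$ and $R>1$ with the following
properties. Let $\scrt$ be the set of maps $B_{2\delta}\to B_{\rho/2}$ that extend
to holomorphic $R$-bi-Lipschitz maps on $B^\C_{2\delta}$. Then
\begin{itemize}
\item[(i)] every $h\in\scre_N$ is an $R$-bi-Lipschitz embedding of $B_\rho$;
\item[(ii)] if $h,h'\in\scre_N$ and $h(B_\delta)$ meets $h'(B_\delta)$, then
$h'=h\theta$ on $B_{2\delta}$, for a unique $\theta\in\scrt$.
\end{itemize}
\end{lem}

\begin{proof}
By Cauchy's estimates and the Inverse Function Theorem, for small $\rho$, each
$h\in\scre_N$ is a uniformly bi-Lipschitz embedding of $B^\C_\rho$ in the
complexification of $M$. The image of $B^\C_{\rho/2}$ contains a neighborhood of
$h(0)$ of fixed size. Take $\delta$ much smaller than that size.
\end{proof}

We call $\theta$ the {\bf transition} from $h'$ to $h$. It is unchanged if $h,h'$
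are replaced by $\gamma h,\gamma h'$.

\begin{lem}\label{lem-borel}
Let a higher rank lattice $\Gamma\subseteq G$ act on a manifold, preserving a
volume. A continuous $\Gamma$-equivariant map from it to a $G$-module takes its
values in the $G$-fixed vectors.
\end{lem}

\begin{proof}
Push the volume forward and average over $G/\Gamma$. This gives a finite
$G$-invariant measure on the module. By Poincar\'e recurrence, almost every
vector is fixed by $\exp Z$, for each $Z$ in a basis of $\Lp$.
\end{proof}

\section{Results about the cohomological equation\label{sect-cohom}}

Let $G$ act on a standard probability space $(X,\mu)$, preserving $\mu$. Fix $\nu$
as in \lref{lem-nu}. A pair $(g,x)\in G\times X$ is an {\bf edge} from $x$ to $gx$.
Reversal, $(g,x)\mapsto(g^{-1},gx)$, preserves $\nu\times\mu$. For a set $S$ of
points or of edges, $|S|$ is its conditional measure, for $\mu$ or $\nu\times\mu$,
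given the ergodic component of $x$. So $|S|$ is an invariant function, and
inequalities involving it hold almost everywhere. For $S\subseteq X$, let
$\partial S$ be the set of edges from $S$ to $X\backslash S$. The bound in (Q1),
applied in each component, gives
\begin{equation}\label{eq-expand}
|\partial S|\ \ge\ (0.99-|S|)\,|S|.
\end{equation}

Let $\scrb$ be a set of edges, closed under reversal, with $|\scrb|\le10^{-4}$.
Call $A\subseteq X$ {\bf loose} if $|A|\le0.2$ and
$|\partial A\backslash\scrb|\le0.7|A|$. By (\ref{eq-expand}), a loose set has
$0.09|A|\le|\scrb|$, so $|A|\le0.002$. The empty set is loose, and so is an
increasing union of loose sets. Thus every loose set lies in one that is maximal
up to null sets. A loose set stays loose if $\scrb$ is enlarged.

Fix a maximal loose set $A$. An edge is {\bf good} if it is not in $\scrb$ and
neither end is in $A$. Let $\partial'S$ be the set of good edges in $\partial S$.

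\begin{lem}\label{lem-prune}
Both of the following are true:
\begin{itemize}
\item[(i)] For almost every $x\notin A$, we have
$\nu\{g:(g,x)\hbox{ is good}\}\ge0.7$.
\item[(ii)] If $S\subseteq X\backslash A$ and $|S|\le1/2$, then
$|\partial'S|\ge0.4|S|$.
\end{itemize}
\end{lem}

\begin{proof}
Let $S\subseteq X\backslash A$. Where $|S|\le0.1$, we have
$|\partial'S|\ge0.7|S|$. Otherwise, intersect $S$ with the invariant set on which
this fails, and add the result to $A$; we get a larger loose set.

The edges that start outside $A$ and are not good have conditional measure at
most $|\scrb|+|A|\le0.003$. So, where $0.1\le|S|\le1/2$, (\ref{eq-expand}) gives
$|\partial'S|\ge0.49|S|-0.003\ge0.4|S|$. This proves (ii). By the same bound, the
set $S$ on which (i) fails has $|S|\le0.01$. By the first paragraph it is null.
\end{proof}

\begin{lem}\label{lem-estimate}
Both of the following are true:
\begin{itemize}
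\item[(i)] Let $u:X\to\R$ be Borel, with $|u(gx)-u(x)|\le1$ on good edges. There
is an invariant function $u_0$ such that, for all $T>0$, the set
$\{x\notin A:|u(x)-u_0(x)|>T\}$ has conditional measure at most $5/T$.
\item[(ii)] In case {\rm(L)}, let $W$ be as in \lref{lem-nu}. Let $u:X\to W$ be
Borel, with $|u(gx)-gu(x)|\le1$ on good edges. Then $|u(x)|\le1$ for almost every
$x\notin A$.
\end{itemize}
\end{lem}

\begin{proof}
{\it Proof of (i):} Let $u_0$ be a conditional median of $u$, and let
$S_t:=\{u>u_0+t\}\backslash A$. A good edge lies in $\partial'S_t$ only for $t$ in
an interval of length at most $1$. So \lref{lem-prune}(ii) gives
$\int_0^\infty|S_t|\,dt\le2.5$. The same holds for $-u$. Now apply Markov's
inequality.

{\it Proof of (ii):} Let $S:=\{x\notin A:|u(x)|>1\}$. For almost every $x\in S$,
with $\nu$-probability at least $0.6$, the edge $(g,x)$ is good and
$|gu(x)|\ge2|u(x)|$. Such an edge has $|u(gx)|>|u(x)|$, so it ends in $S$. These
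edges and their reverses form two disjoint sets of edges starting in $S$. Then
$1.2\,\mu(S)\le\mu(S)$, so $S$ is null.
\end{proof}

\section{The iteration\label{sect-iteration}}

We keep the notation of \secref{sect-cohom}. Identities in $g$ and $x$ are to hold
for each $g$ and almost every $x$.

\begin{thm}\label{thm-lin}
Let $f:G\times X\to\scrd$ be a cocycle such that $f(g,x)$ has derivative $\pi(g)$
at $0$. Assume, for each $k$, that the equation
\begin{equation}\label{eq-lin}
f(g,x)\,H(x)\ =\ H(gx)\,\pi(g)
\end{equation}
has a Borel solution in $k$-jets tangent to the identity. Then it has a Borel
solution $H:X\to\scrd$ tangent to the identity.
\end{thm}

\begin{proof}
Let $\|\cdot\|_r$ be the supremum norm on $B_r^\C$, and let
$g\cdot u:=\pi(g)u\pi(g)^{-1}$. Put $d_j:=2^j+1$, $s_j:=2^{-j/2}/40$, $r_0:=1$ and
$r_{j+1}:=r_j-4s_j$. Then $r_j>1/2$. For a constant $c=c(n)$ chosen below, and
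$\eps_0>0$, define
$$\alpha_j:=c^{j+1}\eps_j,\qquad\eps_{j+1}:=3\alpha_j\exp(-2^js_j).$$
The ratio $\eps_j/\eps_0$ decays faster than any exponential. So we may fix
$\eps_0$ such that $\alpha_j\le s_j/4$ for all $j$.

We construct cocycles $f_j=\pi(g)(\Id+e_j)$ cohomologous to $f$, increasing sets
$\scrb_j$ as in \secref{sect-cohom}, and increasing sets $A_j$, maximal loose for
$\scrb_j$, such that
\begin{itemize}
\item[(a)] $e_j(g,x)$ has no terms of degree less than $d_j$;
\item[(b)] $\|e_j(g,x)\|_{r_j}\le\eps_j$ on the edges that are good for
$(\scrb_j,A_j)$.
\end{itemize}
To start, conjugate $f$ by $v\mapsto\lambda(x)v$, with $\lambda$ a small positive
invariant function. We may thus assume that $f_0:=f$ satisfies
$\|e_0\|_1\le\eps_0$ off a set of edges of conditional measure at most $10^{-5}$.
Let $\scrb_0$ consist of those edges and their reverses.

Suppose stage $j$ is done. Let $\scrp$ be the space of polynomial maps $V\to V$
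with terms of degrees $d_j,\ldots,2d_j-2$, and let $\bar e$ be the part of $e_j$
in $\scrp$.

{\it Claim 1:} There is a Borel map $u:X\to\scrp$ with
\begin{equation}\label{eq-cohom}
\bar e(g,x)\ =\ g^{-1}\cdot u(gx)-u(x).
\end{equation}
{\it Proof of Claim 1:} Let $\psi$ solve (\ref{eq-lin}) for $f_j$ in
$(2d_j-2)$-jets, and let $\psi_<$ be its part of degree less than $d_j$. By (a),
$\pi(g)\psi_<(x)=\psi_<(gx)\pi(g)$ exactly. So the jet $\psi\psi_<^{-1}=\Id+u$ is
also a solution, and this is (\ref{eq-cohom}). {\it End of proof of Claim 1.}

{\it Claim 2:} If $c$ is large enough, we may choose $u$ and a set
$E_j\subseteq X$, with $|E_j|\le10^{-5}2^{-j}$, such that
$\|u(x)\|_{r_j}\le\alpha_j/2$ off $A_j\cup E_j$.
{\it Proof of Claim 2:} Give $\scrp\otimes\C$ the normalized $L^2$ norm on the
complex sphere of radius $r_j$. This norm is adapted in case (L). With
$D:=\dim\scrp$, it is at least $D^{-1/2}\|\cdot\|_{r_j}$. On good edges, $\bar e$
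has $L^2$ norm at most $\eps_j$. Applying (\ref{eq-cohom}) to the reverse of a good
edge, we get $|u(gx)-g\cdot u(x)|\le\eps_j$.

Split $\scrp\otimes\C$ orthogonally into nontrivial irreducible modules and lines
spanned by real fixed vectors. Apply \lref{lem-estimate} to each component of
$u/\eps_j$, with $T:=5\cdot10^5\,2^jD$. Subtracting the invariant functions given
by part (i) does not affect (\ref{eq-cohom}). We get
$\|u(x)\|_{r_j}\le DT\eps_j$ off $A_j$ and a set $E_j$ of the required size. As
$D\le n(2d_j)^n$, a suitable $c$ exists. {\it End of proof of Claim 2.}

Let $u_j:=u$ and $f_{j+1}(g,x):=(\Id+u(gx))^{-1}f_j(g,x)(\Id+u(x))$. With
$u':=g^{-1}\cdot u(gx)=u(x)+\bar e(g,x)$, we have
$$\Id+e_{j+1}\ =\ (\Id+u')^{-1}\circ(\Id+e_j)\circ(\Id+u(x)).$$
As $2d_j-1=d_{j+1}$, (a) holds at stage $j+1$. Form $\scrb_{j+1}$ by adding to
$\scrb_j$ all edges with an end in $E_j$. Its conditional measure stays below
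$10^{-4}$. Extend $A_j$ to a maximal loose set $A_{j+1}$.

On a new good edge, $e_j$, $u(x)$ and $u'$ are all bounded by $\alpha_j\le s_j/4$
on $B^\C_{r_j}$, provided $c\ge4$. By Cauchy's estimate and the contraction
principle, $\Id+u'$ has an inverse on $B^\C_{r_j-2s_j}$ that moves points by at
most $\alpha_j$. So $\|e_{j+1}\|_{r_j-3s_j}\le3\alpha_j$. By (a) and the Schwarz
Lemma,
$$\|e_{j+1}\|_{r_{j+1}}\ \le\ 3\alpha_j(1-s_j)^{d_{j+1}}\ \le\ \eps_{j+1}.$$
This completes the induction.

Each Taylor coefficient of $(\Id+u_0(x))\circ\cdots\circ(\Id+u_j(x))$ is
eventually constant, and the formal limit $H(x)$ solves (\ref{eq-lin}). If $x$
lies in no $A_j$ and no $E_j$, these compositions map $B^\C_{1/2}$ into $B_1^\C$,
so $H(x)$ converges. Such $x$ have positive measure in almost every ergodic
component. By (\ref{eq-lin}), the set where $H$ converges is invariant. So it is
conull.
\end{proof}

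\section{Results about Kazhdan groups\label{sect-kazhdan}}

In this section a Kazhdan group $\Gamma$ acts analytically on $M$. Let $U_*$ be
the set of centers of charts $h$ for which $\Gamma h$ is uniform. This set is
invariant. If $\Gamma h\subseteq\scre_N$, then $h(B_\rho)\subseteq U_*$, with
$\rho$ as in \lref{lem-overlap}. So $U_*$ is open.

\begin{lem}\label{lem-local}
Every invariant probability measure on $F_1M$ is carried by $F_1U_*$.
\end{lem}

\begin{proof}
We may assume the measure is ergodic. Choose, in a Borel way, a chart $k_u$ with
derivative $u$, for each $u\in F_1M$. The cocycle
$f(\gamma,u):=k_{\gamma u}^{-1}\gamma k_u$ is tangent to the identity. The jets of
a given order tangent to the identity form a nilpotent group with no nontrivial
compact subgroup. So, by (Q3), \tref{thm-lin} applies. The map
$u\mapsto k_uH(u)$ is equivariant, and gives an ergodic invariant probability
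measure $m$ on $\scre$. Let $\mu$ be the law of the center.

Fix $N$ with $m(\scre_N)>1/2$. By (Q1) and Borel--Cantelli,
$$\nu_0^{*j}\{\gamma:\gamma h\in\scre_N\}\ \to\ m(\scre_N)$$
for all $h$ in an invariant conull set $Y$. So, for any $h,h'\in Y$, a single
$\gamma$ puts both $\gamma h$ and $\gamma h'$ in $\scre_N$. Hence
$B_\rho\subseteq\Dom(h)$, and \lref{lem-overlap}(ii) holds for all $h,h'\in Y$.

The function $h\mapsto\mu(h(B_\delta))$ is invariant and almost everywhere
positive. Shrinking $Y$, we may assume it is constant. Then there is a finite
maximal family $h_1,\ldots,h_l\in Y$ for which the sets $h_i(B_\delta)$ are
disjoint. Every element of $Y$ has the form $h_i\theta$, with $\theta\in\scrt$.
Each $h_i$ is an analytic local diffeomorphism near the closure of $B_{\rho/2}$.
So the invariant set $Y$ is uniform.
\end{proof}

Let $\scrq=F_1M/{\rm O}(n)$ be the bundle of inner products. Its fibers are
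symmetric spaces of nonpositive curvature, with distance $d$, and $\Gamma$ maps
fibers to fibers isometrically. Let $q_0$ be the metric induced by the embedding
of $M$.

\begin{lem}\label{lem-tight}
There is a constant $c$ such that the following holds. For every $z\in U_*$, there
is an invariant probability measure on $\scrq$, lying over $\overline{\Gamma z}$,
for which $d(\cdot,q_0)^2$ has integral at most $c$.
\end{lem}

\begin{proof}
If $\Gamma h\subseteq\scre_N$, then every limit $h'$ of $\Gamma h$ has
$\Gamma h'\subseteq\scre_N$. So $\overline{\Gamma z}$ is a compact subset of
$U_*$. On it, $\Gamma$ is equicontinuous and has bounded derivatives. In
particular it carries an invariant probability measure $\mu$.

The sections of $\scrq$ at finite $L^2(\mu)$ distance from $q_0$ form a complete
CAT(0) space, in which $\Gamma q_0$ is bounded. So the invariant sections form a
nonempty closed convex set. Let $q$ be its point nearest to $q_0$, and let
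$w:=\exp_q^{-1}(q_0)$, computed in each fiber. The group $\Gamma$ acts orthogonally
on the $L^2$ vertical vector fields along $q$. If $w'$ is an invariant one, then
the sections $\exp_q(tw')$ are invariant, and the first variation formula gives
$\langle w,w'\rangle=0$. The maps $\exp_q^{-1}$ are $1$-Lipschitz. So (Q1) yields
$$0.99\,\|w\|\ \le\ \int\|\gamma w-w\|\,d\nu_0(\gamma)\ \le\
\int\sup_Md(\gamma q_0,q_0)\,d\nu_0(\gamma).$$
The right side is independent of $z$. Take the image of $\mu$ under $q$.
\end{proof}

\section{Results about generic charts\label{sect-generic}}

In \S\S\ref{sect-generic}--\ref{sect-conn}, a higher rank lattice
$\Gamma\subseteq G$ acts analytically on $M$ and preserves a volume $\mu$. Apply
(Q4) to the derivative cocycle. Fix one of the resulting sets $M_\pi$ of positive
measure, with its representation $\pi$. Normalize so that $\mu(M_\pi)=1$ and so
that we are in case (L). For a frame or a chart $h$, put
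$$\gamma*h\ :=\ \gamma\circ h\circ\pi(\gamma)^{-1}.$$

Let $\scrx:=\Gamma\backslash(\scre\times G)$, where
$\gamma(h,g):=(\gamma h,\gamma g)$. The group $G$ acts on the right by
$[h,g]b:=[h\pi(b),gb]$. The {\bf suspension} of a $*$-invariant set
$Y\subseteq\scre$ is the image of $Y\times G$ under $(h,g)\mapsto[h\pi(g),g]$. A
$*$-invariant probability measure $m$ likewise has a suspension $\tm$, obtained
from normalized Haar measure on a fundamental domain. It is $G$-invariant, and it
is ergodic if $m$ is. We use the same constructions with $F_1M$ in place of
$\scre$.

\begin{lem}\label{lem-m}
There is a $*$-invariant probability measure $m$ on $\scre$ for which the center
has law $\mu|M_\pi$.
\end{lem}

\begin{proof}
Using (Q4) and Haar measure on the compact group, we get such a measure on
$F_1M$. Let $X$ be its suspension, with the left action $bx:=xb^{-1}$. Choose Borel
charts $k(u,g)$ with derivative $u$ and with
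$k(\gamma u,\gamma g)=\gamma k(u,g)$. Then $f(b,x):=k(xb^{-1})^{-1}k(x)$ is a well
defined cocycle on $X$ with derivative $\pi(b)$.

Apply (Q4) also to the cocycle of $j$-jets of the action on $M$. On each resulting
set, it reduces to the image of a product of $G$ and a compact group. This image
acts completely reducibly on $j$-jets of functions vanishing at $0$. An invariant
complement to the jets with zero differential gives coordinates in which it is
linear. So there is a measurable field of $j$-jets
$\epsilon_z:(T_zM,0)\to(M,z)$, tangent to the identity, with
$\gamma\epsilon_z=\epsilon_{\gamma z}D_z\gamma$. The jets
$k(u,g)^{-1}\epsilon_zu$, for $u$ over $z$, solve (\ref{eq-lin}).

Let $H$ be given by \tref{thm-lin}, and put $h:=kH$. Then $h(xb)=h(x)\pi(b)$. So
$h(u\pi(g),g)=h_u\pi(g)$ almost everywhere, with $h_u$ independent of $g$, and
$h_{\gamma*u}=\gamma*h_u$. Let $m$ be the law of $h_u$.
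\end{proof}

Write $m=\int m_z\,d\mu(z)$. Here $m_z$ is zero or a probability measure on the
charts centered at $z$, and $m_{\gamma z}=\gamma*m_z$ for all $\gamma$ and $z$. The
ergodic components of $m$ are written $m^e$.

Choose a basis of unit vectors $v_1,\ldots,v_l$ of $V^1$, and elements
$Z_i,Z'_i\in\Lp\backslash\{0\}$, with
\begin{equation}\label{eq-Z}
Z_iv_i=0\qquad\hbox{and}\qquad Z'_iv_i=v_i.
\end{equation}
This is possible because $V^1$ is spanned by vectors of nonzero weight for maximal
abelian subspaces of $\Lp$, and those subspaces have dimension at least $2$. Fix a
finite set $\scrz=-\scrz\subseteq\Lp\backslash\{0\}$ that contains the $Z_i$ and
spans $\Lp$. Let $V^Z$ be the kernel of $Z$ in $V$.

Exhaust $G$ by compact sets $G_N$, and let $K_N\subseteq\scrx$ be the image of
$\scre_N\times G_N$. As $\Gamma\cap G_NG_N^{-1}$ is finite, there is $N'\ge N$ such
that, whenever $[h,g],[h',g]\in K_N$, a single $\gamma$ puts $\gamma h$ and
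$\gamma h'$ in $\scre_{N'}$. When working with $K_N$, we take $\delta,\rho,R,\scrt$
from \lref{lem-overlap} for $N'$. Then \lref{lem-overlap}(ii) applies to such
$h,h'$. Also, $h$ is injective on $B_\rho$, and its Jacobian there, relative to the
invariant volume $\mu$, is bounded above and below in terms of $N$.

We say $p\in\scrx$ is {\bf generic} for $\tm^e$ if
$$\frac1j\sum_{i<j}\psi(p\exp iZ)\ \to\ \int\psi\,d\tm^e$$
for all $Z\in\scrz$, all $N$, and all continuous $\psi$ on $K_N$, extended by zero.
By (Q2), $\tm^e$-almost every point is generic. For an invertible analytic germ
$\theta$ at $0$ with $\theta(0)\in\Dom(h)$, write $[h,g]\theta:=[h\theta,g]$.

\begin{lem}\label{lem-visits}
Let $p=[h,g]$ and $p'=[h',g]$ be generic for $\tm^e$ and $\tm^{e'}$. Assume both
measures give $K_N$ mass greater than $1/2$. Let $Z\in\scrz$. Then $h$ and $h'$ are
defined and injective on $V^Z_\rho$. Suppose $h(v)=h'(v')$, with
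$v,v'\in V^Z_\delta$. Then the germ of $h^{-1}h'$ taking $v'$ to $v$ extends to some
$\theta\in\scrt$, and
\begin{itemize}
\item[(i)] $\theta$ preserves the linear vector field $Z$, and $h'=h\theta$ near
$V^Z_{2\delta}$;
\item[(ii)] the map $r\mapsto r\theta$ is defined $\tm^e$-almost everywhere, and
takes $\tm^e$ to a measure absolutely continuous with respect to $\tm^{e'}$.
\end{itemize}
\end{lem}

\begin{proof}
The set $I$ of integers $i$ with $p\exp iZ$ and $p'\exp iZ$ both in $K_N$ is
unbounded above and below. As $e^{iZ}$ fixes $V^Z$ pointwise, the first assertion
follows. For $i\in I$, let $\theta_i\in\scrt$ be the transition from $h'e^{iZ}$ to
$he^{iZ}$. If $\theta$ is the germ in the statement, then
$\theta_i=e^{-iZ}\theta e^{iZ}$ near $v'$.

In an eigenbasis of $Z$, each Taylor coefficient of $\theta_i$ at $v'$ has the form
$ae^{i\lambda}$, with $\lambda$ real. These are bounded for $i\in I$, so $a=0$ or
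$\lambda=0$. Thus $\theta=\theta_i$, and $\theta$ preserves $Z$ near $v'$, hence on
$B_{2\delta}$. Then $\theta$ maps $V^Z_{2\delta}$ into $V^Z$ and commutes with
$e^{iZ}$ near that set. This gives (i).

The map $r\mapsto r\theta$ commutes with $\exp Z$ and sends $p$ to $p'$. It maps
$K_N$ continuously into some $K_{N''}$. Let $\psi\ge0$ be continuous on $K_{N''}$.
Comparing averages along the orbits of $p$ and $p'$, we get
$$\int_{K_N}\psi(r\theta)\,d\tm^e(r)\ \le\ \int\psi\,d\tm^{e'}.$$
The translates of $K_N$ by powers of $\exp Z$ cover a $\tm^e$-conull set. So (ii)
follows.
\end{proof}

\section{Symmetries of the ergodic components\label{sect-symm}}

Let $X_0:=\Gamma\backslash(M\times G)$, with the measure $\mu_0$ induced by $\mu$.
For a Borel set $S\subseteq\scrx$, let $S^\flat$ be the set of $[z,g]\in X_0$ with
$m_z\{h:[h\pi(g),g]\in S\}>0$. Almost every point of $S$ lies over $S^\flat$.

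\begin{lem}\label{lem-density}
Let $V'$ be $V^0$, or $V^Z$ for some $Z\in\scrz$. For $\tm$-almost every
$[h,g]\in S$, the set $\{v\in V':[h(v),g]\in S^\flat\}$ has upper Lebesgue density
$1$ at $0$ in $V'$.
\end{lem}

\begin{proof}
Choose $\scrz'=-\scrz'\subseteq\scrz$ with common kernel $V'$. Let $P_\eps$ be the
product of $\tm$ and the uniform probability on $V'_\eps$. Fix $\eta>0$, and fix $N$
with $\tm(\scrx\backslash K_N)<\eta/\#\scrz'$. Below, $c$ denotes various constants
depending only on $N$.

{\it Claim:} For $\eps<\delta/2$ and every open $O\subseteq X_0$,
$$P_\eps\{([h,g],v)\,:\,[h,g]\in K_N,\ [h(v),g]\in O\}\ \le\ \eta+c\,\mu_0(O).$$
{\it Proof of claim:} Let $J_j:=\{1\}\cup\exp(j\scrz')$, and let $K^j$ be the set of
$p$ with $pJ_j\subseteq K_N$. Then $\tm(K_N\backslash K^j)<\eta$. Define a convex
open set
$$\Omega_j\ :=\ V'_\eps\ \times\
\{w\in(V')^\perp:|\pi(s)w|<\eps\hbox{ for all }s\in J_j\}.$$
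Its second factor shrinks to $\{0\}$ as $j\to\infty$.

Suppose $[h,g],[h',g]\in K^j$ and $h(v)=h'(v')$, with $v,v'\in\Omega_j$. For
$s\in J_j$, let $\theta_s$ be the transition from $h'\pi(s)$ to $h\pi(s)$. It takes
$\pi(s)^{-1}v'$ to $\pi(s)^{-1}v$, so $|\theta_s(0)|<(2+2R)\eps$. The maps
$\theta_1$ and $\pi(s)\theta_s\pi(s)^{-1}$ are analytic on $\Omega_j$ and agree near
$v'$. So they agree at $0$. Therefore $\theta_1(0)\in(2+2R)\Omega_j$, and
$$h'(0)\ \in\ h\big(B_\rho\cap(2+2R)\Omega_j\big).$$

Thus, for fixed $g$ and $y\in M$, the charts $h'$ with $[h',g]\in K^j$ and
$y\in h'(\Omega_j)$ have their centers in a set of $\mu$-measure at most
$c\,{\rm vol}(\Omega_j)$. Substituting $y=h(v)$ and using Fubini's Theorem, we get
$$\int_{K^j}\int_{\Omega_j}1_O[h(v),g]\,dv\,d\tm\ \le\
c\,{\rm vol}(\Omega_j)\,\mu_0(O).$$
Divide by ${\rm vol}(\Omega_j)$, replace $K^j$ by $K_N$ at a cost of $\eta$, and
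apply Fatou's Lemma. {\it End of proof of claim.}

Choose a compact $E$ and an open $O$ with $E\subseteq S^\flat\subseteq O$ and
$c\,\mu_0(O\backslash E)<\eta$. If $[h(0),g]\in S^\flat$, then $[h(v),g]\in O$ for
small $v$. Apply the claim to $O\backslash E$. We find that the $P_\eps$-probability
that $[h,g]\in S$ while $[h(v),g]$ is not a point of $S^\flat$ has upper limit at
most $3\eta$ as $\eps\to0$. So it tends to $0$. Pass to an almost everywhere
convergent subsequence.
\end{proof}

Recall that $l=\dim V^1$.

\begin{lem}\label{lem-tau}
For almost every ergodic component $m^e$, the following holds. Let $\scrg$ be an
$m^e$-conull Borel set. For $m^e$-almost every $h$, there is an analytic map
$(t,v)\mapsto\tau_t(v)\in V$, defined near $(0,0)$ in $\R^l\times V$, with
$\tau_0=\Id$, such that
\begin{itemize}
\item[(i)] its restriction to $\R^l\times V^0$ is a local diffeomorphism at $(0,0)$;
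\item[(ii)] $h\tau_t\in\scrg$ for almost every small $t$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $l>0$ and that $\scrg$ is $*$-invariant. Fix a small $\eta>0$.
Using small pieces of the sets $\scre_N\times G_N$, cover a conull part of $\scrx$
by countably many Borel sets $S$, each lying in some $K_N$, such that
\begin{itemize}
\item each point of $S$ is generic for a component that gives $K_N$ mass greater
than $1/2$;
\item transitions between points $[h,g],[h',g]$ of $S$ satisfy
$\|D\theta(0)-\Id\|<\eta$.
\end{itemize}

For almost every $e$, \lref{lem-density} provides one of these sets $S$, and a point
$[h,g]\in S$, generic for $\tm^e$, with the following property. For each $i$ there
are arbitrarily small $v\in V^{Z_i}\backslash\{0\}$, with $|v/|v|-v_i|<\eta$, for
which some $[h',g]\in S$ has $h'(0)=h(v)$. Make such a choice for each $i$. Let
$\theta_i$ be the transition, so $\theta_i(0)=v$, and let $[h',g]$ be generic for
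$\tm^{e_i}$. Put
$$\tau^i_s:=\theta_i\,e^{sZ'_i}\,\theta_i^{-1}\,e^{-sZ'_i},\qquad
\tau_t:=\tau^1_{t_1}\cdots\tau^l_{t_l},\qquad t\in[-1,1]^l.$$
The velocity of $\tau_s^i(0)$ at $s=0$ is $D\theta_i(w)Z_i'w$, where
$w=\theta_i^{-1}(0)$. By (\ref{eq-Z}), it equals $-|v|\,(v_i+O(\eta+|v|))$, with
the coefficient of $\eta$ depending only on $Z_i'$. So (i) holds if $\eta$, and
then the vectors $v$, are small enough.

Apply to a point of $\scrx$, on the right and in this order, $\theta_i$,
$\exp(sZ'_i)$, $\theta_i^{-1}$ and $\exp(-sZ_i')$. Both $\tm^e$ and $\tm^{e_i}$ are
$G$-invariant. By \lref{lem-visits}(ii), used in both directions, the composite is
defined $\tm^e$-almost everywhere and takes $\tm^e$ to a measure absolutely
continuous with respect to $\tm^e$. Do this for $i=1,\ldots,l$, with $s=t_i$. For
each $t$, almost every $[k,b]$ is then sent into the suspension of $\scrg$.

All partial products in $\tau_t$ are uniformly Lipschitz on a fixed ball, and move
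$0$ by $O(\max|v|)$. So, once $\max|v|$ is small compared with the radius of a ball
about $0$ in $\Dom(k)$, the image of $[k,b]$ is $[k\tau_t,b]$. Take a sequence of
choices with $\max|v|\to0$, and apply Fubini's Theorem. For $m^e$-almost every $k$,
we find $b\in G$ and one of these families such that
$k\pi(b)\tau_t\pi(b)^{-1}\in\scrg$ for almost every $t$. Conjugation by $\pi(b)$
preserves (i).
\end{proof}

\section{The connection\label{sect-conn}}

A {\bf superrigid structure} on a $C^\infty$ $\Gamma$-manifold $\Sigma$ consists of
a connection $\nabla$, a Riemannian metric $q$ and representations $\pi_z$ of $G$ on
$T_z\Sigma$, all $C^\infty$ in $z$, such that
\begin{itemize}
\item[(S1)] $\nabla$ is $\Gamma$-invariant;
\item[(S2)] $q_z$ is adapted to $\pi_z$, and $D_z\gamma\circ\pi_z(\gamma)^{-1}$ is
an isometry that intertwines $\pi_z$ with $\pi_{\gamma z}$.
\end{itemize}
The isomorphism class of $\pi_z$ is then invariant and locally constant.

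The charts of different ergodic components need not fit together. In the next proof
we average them along $V^0$, and use \lref{lem-tau} in the remaining directions.

\begin{lem}\label{lem-structure}
Some dense open invariant subset of $M$ has a superrigid structure.
\end{lem}

\begin{proof}
Fix $N$. Let $Y$ be the set of $h\in\scre$ whose component $m^e$ has
$\tm^e(K_N)>1/2$, and for which $[h\pi(g),g]$ is generic for $\tm^e$ for almost
every $g$. It is a $*$-invariant Borel set, and $m(Y)\to1$ as $N\to\infty$. For
$h\in Y$, call $h(V^0_\delta)$ the {\bf plaque} of $h$. Let $Y(h)$ be the set of
$h'\in Y$ whose plaques meet it.

Given $h'\in Y(h)$, choose one $g$ that works for both $h$ and $h'$, and apply
\lref{lem-visits} for every $Z\in\scrz$. The resulting $\theta\in\scrt$ preserves
all the vector fields of $\Lg$. So, as a germ along $V^0_{2\delta}$, it commutes with
$\pi(G)$. Hence
\begin{equation}\label{eq-plaque}
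h'=h\theta\hbox{ near }V^0_{2\delta},\qquad\theta(V^0_{2\delta})\subseteq V^0_\rho,
\end{equation}
and the pair $\gamma*h,\gamma*h'$ has the same $\theta$. Also, $h$ is injective on
$V^0_\rho$.

Let $J(h'):=|\det(D\theta(0)|V^0)|$. Define a finite measure on $Y(h)$ by
$$\lambda^h\ :=\ J^{-1}\int_{V^0_\rho}m_{h(w)}|Y(h)\ dw.$$
(If $V^0=0$, then $dw$ is the unit mass.) Fix a $C^\infty$ function $\beta\ge0$
with compact support in $V^0_\delta$, positive on $V^0_{\delta/2}$. Put
$\beta(h',z):=\beta(v')$ if $z=h'(v')$ with $v'\in V_\delta^0$, and
$\beta(h',z):=0$ otherwise. For $z$ in the plaque of $h$, let
$\lambda_z:=\beta(\cdot,z)\lambda^h$.

The measure $\lambda_z$ does not depend on $h$. Indeed, suppose the plaques of
$h_1$, $h_2$ and $h'$ contain $z$, and write $h'=h_1\theta_1=h_2\theta_2$. Near
$h'(0)$ the two parameters $w$ are related by $\theta_2\theta_1^{-1}$, whose
Jacobian on $V^0$ there is $J_2(h')/J_1(h')$. It also follows that
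$\gamma*\lambda_z=\lambda_{\gamma z}$.

Let $\sigma_0$ be the triple formed by the flat connection, the Euclidean metric and
the constant field of representations $\pi$ on $V$. Where $\lambda_z\ne0$, let
$\sigma(z)=(\nabla_z,q_z,\pi_z)$ be the $\lambda_z$-average of
$(h'_*\sigma_0)(z)$. This makes sense, since values of connections at $z$ form an
affine space and, by (\ref{eq-plaque}), the third entry is the same for all $h'$.
At the point $v'$ with $h'(v')=z$, we have
$$D(\gamma*h')\ =\ D_z\gamma\circ\pi_z(\gamma)^{-1}\circ Dh'.$$
Also, $\pi(\gamma)$ preserves the flat connection. So $\sigma$ satisfies (S1) and
(S2) wherever it is defined.

For $h\in Y$ and $v\in V^0_\delta$, let $s_h(v):=(h^*\sigma)(v)$. Then
$$s_h(v)\ =\ \frac{\int\beta(\theta^{-1}v)\,(\theta_*\sigma_0)(v)\,d\lambda^h}
{\int\beta(\theta^{-1}v)\,d\lambda^h}.$$
As $\theta\in\scrt$, the integrands, extended by zero, have uniformly bounded
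derivatives of each order in $v$. So $s_h$ is $C^\infty$ on the open set where the
denominator is positive. That set contains $0$ for almost every $h\in Y$, by
\lref{lem-density} applied to $V^0$ and the suspension of $Y$. The formula shows
that $s_{\gamma*h}=s_h$. So $s_h$, with its domain, is almost everywhere constant on
each ergodic component.

Apply \lref{lem-tau} to the sets on which it is constant. For almost every $h\in Y$
we get a family $\tau_t$ such that, for almost every small $t$ and all small
$v\in V^0$,
$$\sigma\big(h\tau_t(v)\big)\ =\ (h\tau_t)_*\,s_h(v).$$
The right side is $C^\infty$ in $(t,v)$, and $(t,v)$ are coordinates near $h(0)$.

Consider the set of points near which $\sigma$ is defined almost everywhere and
agrees almost everywhere with a $C^\infty$ triple. It is open and invariant, and by
continuity it has a superrigid structure. We have shown that it contains the center
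of almost every $h\in Y$. Letting $N$ and $M_\pi$ vary, we get such sets
$U_1,U_2,\ldots$, with conull union. The disjoint open invariant sets
$U_j\backslash\overline{U_1\cup\cdots\cup U_{j-1}}$ have dense union.
\end{proof}

\section{Results about superrigid structures\label{sect-models}}

In this section $\Gamma\subseteq G$ is a higher rank lattice, and $\Sigma$ is a
nonempty $C^\infty$ $\Gamma$-manifold with an invariant volume and a superrigid
structure. It need not be compact or connected. We assume all the $\pi_z$ are
isomorphic to one representation $\pi$ on $V:=\R^{\dim\Sigma}$, with adapted inner
product.

The isometries $V\to T_z\Sigma$ that intertwine $\pi$ with $\pi_z$ form a principal
bundle, whose group is the centralizer of $\pi(G)$ in ${\rm O}(V)$. (They exist by
polar decomposition.) By (S2), $\Gamma$ acts on this bundle by $*$. Let $Q$ be any
$*$-invariant $C^\infty$ reduction of it, with compact group $C$ and Lie algebra
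$\Lc$. Project the connection form of $\nabla$ to $\Lc$ along a
$(G\times C)$-invariant complement. With the canonical $V$-valued form, this
trivializes $TQ$. So we get vector fields $X_\xi$ on $Q$, for
$\xi\in\Ll:=V\oplus\Lc$. With $\phi(g):=\pi(g)\oplus\Id$, we have
$$\gamma_*X_\xi\ =\ X_{\phi(\gamma)\xi}.$$
Give $\Ll$ an adapted $C$-invariant inner product. Let $\Phi^\xi$ be the time one
map of $X_\xi$, where it is defined. Define $\kappa$ by
$[X_\xi,X_\eta]=X_{\kappa(\xi,\eta)}$. By \lref{lem-borel}, $\kappa$ is a $G$-fixed
tensor at each point, and so is a $\Gamma$-invariant function on $Q$.

\begin{lem}\label{lem-product}
Some nonempty invariant open subset of $\Sigma$ is equivariantly diffeomorphic to
$\Sigma'\times B$, where $B$ is a ball with trivial action, and $\Sigma'$ has a
superrigid structure and an ergodic invariant volume.
\end{lem}

\begin{proof}
Let $\psi$ be an invariant Borel function, with values in $[0,1]$, on an invariant
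open subset of $\Sigma$. Lift it to $Q$, and work over that subset.

{\it Claim 1:} For all $w\in V^1$, we have $X_w\psi=0$ as a distribution.
{\it Proof of Claim 1:} Let $\omega(w)$ be the integral of
$|\psi\circ\Phi^w-\psi|$, with the integrand set equal to $1$ where it is undefined.
Then $\omega(\pi(\gamma)w)=\omega(w)$, and $\omega(w)\to0$ as $w\to0$. So the claim
holds whenever $0$ is in the closure of $\pi(\Gamma)w$. Let $v$ be an eigenvector of
$Z\in\Lp$ with positive eigenvalue. For almost every $g$, recurrence in
$\Gamma\backslash G$ gives $\gamma_j$ and $t_j\to\infty$ with $\gamma_jg\exp(t_jZ)$
bounded. Then $\pi(\gamma_j)\pi(g)v\to0$. Such vectors $\pi(g)v$ span $V^1$.
{\it End of proof of Claim 1.}

{\it Claim 2:} The function $\psi$ is an $L^1_{\rm loc}$ limit of $C^\infty$
invariant functions, defined on invariant open sets.
{\it Proof of Claim 2:} Since $\kappa$ is $G$-fixed, the fields $X_\xi$ with
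$\xi\in V^0\oplus\Lc$ span a foliation. Let $\psi_\eps(u)$ be the average of
$\psi(\Phi^\xi u)$ over such $\xi$, against a $C^\infty$ radial weight supported in
$|\xi|<\eps$. We use it on the open set where $\xi\mapsto\Phi^\xi u$ embeds the
closed $\eps$-ball. It is $(\Gamma\times C)$-invariant, and tends to $\psi$ as
$\eps\to0$. Its derivatives of all orders along the leaves are locally bounded, and
Claim 1 applies to it. By elliptic regularity it agrees almost everywhere with a
$C^\infty$ function. {\it End of proof of Claim 2.}

Choose an invariant submersion $f$ from a nonempty invariant open set to $\R^d$,
with $d\ge0$ maximal. By maximality, the differential of any $C^\infty$ invariant
function, on any invariant open subset, vanishes on $\ker df$. By Claim 2, every
bounded invariant Borel function is almost everywhere constant on each connected
component of almost every fiber of $f$. Apply this to a function whose level sets
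give the ergodic decomposition. We obtain a fiber $f^{-1}(b)$ and a connected
component of it whose $\Gamma$-orbit $\Sigma_1$ carries an ergodic invariant volume.

By \lref{lem-borel}, $df\circ u$ vanishes on $V^1$ for $u\in Q$. So $\pi_z$
preserves $\ker df$ and is trivial on its orthogonal complement $E$. By (S2), $E$ is
$\Gamma$-invariant. Projecting $\nabla$ along $E$ gives $\Sigma_1$ a superrigid
structure. Let $B$ be a small ball about $b$. Let $\Sigma'$ be the set of points of
$\Sigma_1$ from which all closed radii of $B$ lift to curves tangent to $E$. It is
open, invariant and, for small $B$, nonempty. The lifts define an equivariant open
embedding of $\Sigma'\times B$.
\end{proof}

Let $L$ be a simply connected Lie group, and let $P$ be a finite disjoint union of
spaces $\Lambda_i\backslash L$, with each $\Lambda_i$ a lattice. A diffeomorphism
$a$ of $P$ is {\bf affine} if $a(pl)=a(p)\alpha(l)$ for an automorphism $\alpha$ of
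$L$. Let $\Gamma$ and a compact Lie group $C$ have commuting affine actions on $P$.
Let $P_0$ be an open conull $(\Gamma\times C)$-invariant set on which $C$ acts
freely. We call the $\Gamma$-manifold $P_0/C$ an {\bf affine model}.

The next lemma should be compared with \cite{RW2}. We need it for the manifolds
$\Sigma'$, which are only $C^\infty$ and may be noncompact.

\begin{lem}\label{lem-affine}
If the volume of $\Sigma$ is ergodic, then $\Sigma$ is equivariantly diffeomorphic
to an affine model.
\end{lem}

\begin{proof}
Choose $Q$ with $C$ minimal. By ergodicity and continuity, the image of $\kappa$ is
one $C$-orbit. A level set of $\kappa$ is then an invariant reduction, so $\kappa$
is constant. It makes $\Ll$ a Lie algebra on which $G\times C$ acts by
automorphisms. Let $L$ be the simply connected group of $\Ll$. The $X_\xi$ generate
a locally simply transitive local right action of $L$ on $Q$. The density defined by
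the $X_\xi$ is $(\Gamma\times C)$-invariant. By ergodicity it is a multiple of the
lifted volume, so it has finite mass.

Let $\La\subseteq\Lp$ be maximal abelian. For $Z\in\La\backslash\{0\}$, let $\Ls_Z$
and $\Ln_Z$ be the sums of the eigenspaces of $Z$ in $\Ll$ with eigenvalues $\le0$
and $>0$. These are subalgebras, finite in number, with $\Ln_Z\subseteq\Ls_{-Z}$.
Let $S_Z$ and $N_Z$ be their subgroups.

Let $r_Z(u,g)>0$ be the supremum of the $r\le1$ such that $\Phi^{\phi(g)\xi}u$ is
defined for all $\xi\in\Ls_Z$ with $|\xi|\le r$. It descends to
$\Gamma\backslash(\Sigma\times G)$, and does not decrease when $g$ is replaced by
$g\exp Z$. By (Q2) it is almost everywhere constant. Replace $\La$ by its conjugate
under a typical $g$. Then, for all $Z$ and all $u$ in an open conull set,
$\Phi^\xi u$ is defined for all $\xi$ in a fixed neighborhood of $0$ in $\Ls_Z$.

These maps have constant Jacobians and are almost everywhere invertible, so they
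preserve the finite measure. Thus $T(\exp\xi):=\Phi^\xi$ is a continuous local
homomorphism from each $S_Z$ to the measure preserving transformations of $Q$,
acting on the right. Define $T_Z$ near $1$ in $L$ by $T_Z(ns):=T(n)T(s)$, for
$n\in N_Z$ and $s\in S_Z$.

For $Z'$ near $Z$, we have $\Ls_{Z'}\subseteq\Ls_Z$ and
$\Ln_{Z'}=\Ln_Z\oplus(\Ln_{Z'}\cap\Ls_Z)$. An element near $1$ can be written
$nn's$, with $n\in N_Z$, $n'\in N_{Z'}\cap S_Z$ and $s\in S_{Z'}$. Both $T_Z$ and
$T_{Z'}$ send it to $T(n)T(n')T(s)$. Since $\La\backslash\{0\}$ is connected, all
the $T_Z$ have the same germ $T$. Then $T(ls)=T(l)T(s)$ for small $l\in L$ and small
$s$ in any $S_Z$. So $T$ is a local homomorphism, and it extends to all of $L$.

By Mackey's point realization theorem \cite{M}, there is a measure isomorphism
$\iota$ from $Q$ to a standard Borel $L$-space $P$ that realizes $T$. By Fubini's
Theorem, near each point $\iota$ agrees almost everywhere with a map
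$ul\mapsto\iota(u)l$. So we may take $P$ to be a countable union of orbits of
positive finite measure. As $\iota$ is essentially injective, the stabilizers are
discrete, hence lattices. After a change on a null set, $\iota$ is a local
diffeomorphism. Being essentially injective, it is an embedding, with open conull
image.

The group $\Gamma\times C$ transforms the fields $X_\xi$ by automorphisms of $\Ll$.
So it normalizes the $L$-action on $P$ almost everywhere, and therefore extends to
an affine action. It permutes the $L$-orbits transitively, by ergodicity, and
preserves their measures. So there are finitely many. Finally, $\Sigma=Q/C$.
\end{proof}

\section{The main theorems\label{sect-main}}

\begin{thm}\label{thm-kazhdan}
Let a Kazhdan group $\Gamma$ act analytically on a closed connected analytic
manifold $M$. The following are equivalent:
\begin{itemize}
\item[(a)] $\Gamma$ preserves a probability measure $\mu$ on $M$ and a measurable
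Riemannian metric defined $\mu$-almost everywhere.
\item[(b)] $\Gamma$ preserves a probability measure on $F_1M$.
\item[(c)] $\Gamma$ preserves an analytic Riemannian metric on $M$.
\end{itemize}
\end{thm}

\begin{proof}
The implication (c\,$\Rightarrow$a) is immediate. An invariant probability measure
on $\scrq$ lifts to one on $F_1M$, which gives (a\,$\Rightarrow$b). Assume (b). By
\lref{lem-local}, the open set $U_*$ is nonempty.

{\it Claim:} $U_*$ is closed.
{\it Proof of claim:} Assume, for a contradiction, that $z_j\in U_*$ and
$z_j\to z\notin U_*$. Let $\Gamma h\subseteq\scre_N$. Suppose that
$\gamma_jz_j\to h(0)$ along a subsequence. By \lref{lem-overlap}(i), the sets
$\gamma_j^{-1}h(B_\rho)\subseteq U_*$ then contain balls of a fixed radius about
$z_j$. So $z\in U_*$, which is false. Hence each point of $U_*$ has a neighborhood
that misses $\Gamma z_j$ for all large $j$.

The measures on $\scrq$ given by \lref{lem-tight} for the points $z_j$ form a tight
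sequence. A limit is an invariant probability measure lying over $M\backslash U_*$.
Its lift to $F_1M$ contradicts \lref{lem-local}. {\it End of proof of claim.}

So $U_*=M$. By compactness, all elements of $\Gamma$ extend holomorphically, with a
common bound, to one complex neighborhood of $M$. By Montel's Theorem, their closure
is a compact group of diffeomorphisms with the same property. The Haar average of
$q_0$ over that group is an invariant analytic metric.
\end{proof}

\begin{cor}\label{cor-surface}
An analytic action of a Kazhdan group on a closed connected surface that preserves a
probability measure has finite image.
\end{cor}

\begin{proof}
Pass to an ergodic measure. By (Q3), applied to the derivative, (a) of
\tref{thm-kazhdan} holds. So the action is isometric. The identity component of the
isometry group of a closed surface is a torus, possibly trivial, or ${\rm SO}(3)$.
Kazhdan subgroups of these are finite; for ${\rm SO}(3)$, see \cite{Z2}.
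\end{proof}

\begin{thm}\label{thm-lattice}
Let a higher rank lattice $\Gamma$ act analytically on a closed connected analytic
manifold $M$, preserving a volume. Then there is a dense open invariant set
$U\subseteq M$ such that:
\begin{itemize}
\item[(i)] $U$ has a superrigid structure, and so an invariant $C^\infty$
connection;
\item[(ii)] $U$ is a disjoint union of invariant open sets, each equivariantly
$C^\infty$ diffeomorphic to the product of an affine model and a ball with trivial
action;
\item[(iii)] if the action is effective, then it is free on $F_kU$ for all $k\ge1$;
\item[(iv)] if the action preserves no analytic Riemannian metric on $M$, then it is
proper on $F_kU$ for all $k\ge1$.
\end{itemize}
\end{thm}

\begin{proof}
Start with the set given by \lref{lem-structure}. By \lref{lem-product} and
\lref{lem-affine}, each of its nonempty invariant open subsets contains a product as
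in (ii). Let $U$ be the union of a maximal disjoint family of such products. Then
$U$ is dense, and (i) and (ii) hold.

For the rest it suffices to take $k=1$. If $\gamma$ fixes a frame at $z\in U$, then
it fixes every geodesic of $\nabla$ through $z$ pointwise. So $\gamma$ is the
identity near $z$ and, being analytic, on all of $M$. This proves (iii).

Suppose $\pi_z$ is trivial for some $z\in U$. Then $q$ is an invariant metric on a
nonempty invariant open set, and \tref{thm-kazhdan} gives an invariant analytic
metric on $M$. So, under the hypothesis of (iv), every $\pi_z$ is nontrivial. A
nontrivial representation of $G$ has finite kernel and closed image in the special
linear group. By (S2),
$$\|D_z\gamma\|_q\ =\ \|\pi_z(\gamma)\|_q\ \to\ \infty
\qquad\hbox{as }\gamma\to\infty\hbox{ in }\Gamma,$$
uniformly for $z$ in compact subsets of $U$. Thus a compact subset of $F_1U$ meets
only finitely many of its translates. This proves (iv).
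\end{proof}

\end{document}
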